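\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[bookmarks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\gd}{\nabla}
\newcommand{\lp}{\Delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Greg}{\Gamma_{\mathrm{reg}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Optimal Fill-Ins of Flat Tori]{Optimal Fill-Ins of Flat Tori in All Dimensions}
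\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 3$, and let $\Omega$ be a compact oriented $n$-manifold bounded by a torus in which exactly one direction of homology dies, for example $B^2\times T^{n-2}$. We consider metrics on $\Omega$ with $R\ge -n(n-1)$ whose boundary is flat and weakly mean convex. We find the optimal upper bound for the total mean curvature for every flat boundary metric, and we show that it is attained exactly by compact Horowitz--Myers domains. This improves an estimate of Y.~Wang, which requires $n\le 7$ and is sharp only in the limit of large tori. Along the way we extend the systolic inequality of Brendle--Hung, and their solution of the Horowitz--Myers conjecture, to all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound for the scalar curvature of a compact manifold limits how mean convex its boundary can be. The model result is due to Shi and Tam \cite{ST}: among metrics on a strictly convex Euclidean domain with $R\ge0$, $H>0$ and the Euclidean boundary metric, the flat one has the largest total mean curvature. Gromov \cite{Gromov} conjectured that $\int H$ is always bounded in terms of the boundary metric and a lower bound for $R$. For mean convex fill-ins of spheres this was established by Shi--Wang--Wei \cite{SWW}. B\"ar \cite{Bar} and Frenck--Hanke--Hirsch \cite{FHH} proved it for spin fill-ins, with a constant that also depends on a lower bound for $H$, and \cite{FHH} covers many non-spin fill-ins as well. The role of the lower bound for $H$ is examined in \cite{Bar2}, \cite{ZWang}.

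These general theorems do not identify the best constant. For flat tori, the closest result is the following.

\begin{theorem}[Y.~Wang \cite{Wang}]\label{thm:Wang}
Let $3\le n\le 7$. Let $g$ be a metric on $B^2\times T^{n-2}$ with $R_g\ge -n(n-1)$, whose boundary $(\Sigma,\gamma)$ is flat and satisfies $H_g>0$. Then
\[
\frac{1}{\vol(\Sigma)}\int_\Sigma H_g\,d\vol_\gamma\le n-1+\frac12\Big(\frac{4\pi}{n\sigma}\Big)^n,
\]
where $\sigma$ is the least length of a loop in $\Sigma$ that winds nontrivially around the factor $\p B^2$.
\end{theorem}

This bound is approached by large domains in the Horowitz--Myers metric \cite{HM}. For small tori it grows like $\sigma^{-n}$, whereas the spinorial bound \cite[Theorem 3]{Bar} has the natural growth under scaling but is weaker for large tori. The restriction $n\le7$ comes from the systolic inequality of Brendle and Hung \cite{BH}, which is proved by minimal slicing.

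Here we determine the exact bound for every flat torus in every dimension. For $n\ge3$ and $p>0$, put
\begin{equation}\label{eqn:Phi}
F(r)=\sqrt{1-r^{-n}},\qquad \Phi(p)=\max_{r\ge1}\big((n-1)F(r)+p\,r^{1-n}\big).
\end{equation}
Let $\Omega$ be a compact, connected, oriented $n$-manifold whose boundary $\Sigma$ is an $(n-1)$-torus. We say that $\Omega$ \emph{has meridian} $m$ if the kernel of $H_1(\Sigma;\bZ)\to H_1(\Omega;\bR)$ is infinite cyclic with generator $m$. The class $m$ is then primitive. The kernel is never zero, since otherwise the volume form of $\Sigma$ would extend to a closed form on $\Omega$. So $\Omega$ has meridian $[S^1]$ whenever $\Sigma=S^1\times T^{n-2}$ and the projection to $T^{n-2}$ extends to $\Omega$.

To each flat metric $\gamma$ on $\Sigma$ and each primitive class $m$ we associate in Section \ref{sec:model} a Horowitz--Myers domain $\Omega_{\gamma,m}\cong B^2\times T^{n-2}$. It has scalar curvature $-n(n-1)$, boundary $(\Sigma,\gamma)$ and meridian $m$. Our main result is the following.

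\begin{theorem}\label{thm:main}
Let $n\ge3$, and suppose that $\Omega^n$ has meridian $m$. Let $g$ be a metric on $\Omega$ such that
\begin{itemize}
\item $R_g\ge -n(n-1)$ in $\Omega$;
\item the induced metric $\gamma$ on $\Sigma=\p\Omega$ is flat;
\item $H_g\ge0$ on $\Sigma$ with respect to the outward normal.
\end{itemize}
Let $\ell$ be the length of the closed geodesics of $\gamma$ in the class $m$. Then
\begin{equation}\label{eqn:main}
\frac{1}{\vol(\Sigma)}\int_\Sigma H_g\,d\vol_\gamma\le\Phi\Big(\frac{2\pi}{\ell}\Big).
\end{equation}
Equality holds if and only if $(\Omega,g)$ is isometric to $\Omega_{\gamma,m}$.
\end{theorem}

The function $\Phi$ is increasing, and we will see that
\begin{equation}\label{eqn:Phi-bounds}
n-1<\Phi(p)<\min\Big\{n-1+\frac12\Big(\frac{2p}{n}\Big)^n,\ \sqrt{(n-1)^2+p^2}\Big\}.
\end{equation}
Since $\ell\ge\sigma$, the bound \eqref{eqn:main} is strictly smaller than that of Theorem \ref{thm:Wang} for every $\gamma$.

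To reach dimensions $n\ge8$ we need a systolic inequality there.

\begin{theorem}\label{thm:systolic}
Let $n\ge3$, and let $(M^n,g)$ be compact and oriented with $R_g\ge-n(n-1)$. Let $\vartheta:M\to T^{n-2}$ be smooth, and let $\Xi$ be a closed one-form on $\p M$ with $\int_{\p M}\Xi\wedge\vartheta^*d\vol_{T^{n-2}}\neq0$. Let $p$ be a positive continuous function on $\p M$ such that $\int_\alpha p\,ds\ge2\pi$ for every loop $\alpha$ in $\p M$ for which $\int_\alpha\Xi\ne0$ and $\vartheta\circ\alpha$ is null-homotopic. Then
\[
\min_{\p M}\big(H_g-\Phi(p)\big)\le0.
\]
\end{theorem}

Taking $p$ constant and using \eqref{eqn:Phi-bounds} gives \cite[Theorem 1.3]{BH} without the assumption $n\le7$. For $n\le 7$, Theorem \ref{thm:systolic} is a mild refinement of the argument in \cite{BH}, where the expression in \eqref{eqn:Phi} already appears in an intermediate step. The new content is the case $n\ge8$. It yields the Horowitz--Myers inequality in all dimensions, under the topological assumption of \cite[Theorem 1.5]{BH}.

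\begin{theorem}\label{thm:HM}
Let $n\ge3$, suppose that $\Omega^n$ has meridian $m$, and let $\gamma$ be a flat metric on $\Sigma=\p\Omega$ in which $m$ has length $\ell$. Let $g$ be a metric on $\Omega\cup(\Sigma\times[r_0,\infty))$ with $R_g\ge-n(n-1)$. Suppose that on the end
\[
g=\bar g+r^{2-n}Q+e,\qquad |e|_{\bar g}+|\bar De|_{\bar g}=o(r^{-n}),
\]
where $\bar g=r^{-2}dr^2+r^2\gamma$ and $Q$ is a symmetric two-tensor on $\Sigma$. Then
\[
\int_\Sigma\Big(n\tr_\gamma Q+\Big(\frac{4\pi}{n\ell}\Big)^n\Big)d\vol_\gamma\ge0.
\]
\end{theorem}

The proof of \eqref{eqn:main} uses the quasi-spherical extension of Bartnik \cite{Bartnik} and Shi--Tam, as does \cite{Wang}. We run it over the Horowitz--Myers metric rather than the hyperbolic cusp, so that nothing is lost on the model. In the equality case we first show that the metric is static, by a deformation argument of a familiar kind (cf.\ \cite{Corvino}, \cite{Woolgar}). We then apply a Bochner formula related to the Reilly formula of Li--Xia \cite{LX}. For complete manifolds of dimension at most $7$, rigidity was proved by another method in \cite{BH2}.

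Theorem \ref{thm:systolic} is proved by Schoen--Yau descent \cite{SY} through Gromov's $\mu$-bubbles \cite{Gromov}, which may be singular. The idea of gaining scalar curvature near the singular set from a superharmonic function, and then shielding that set as in Lesourd--Unger--Yau \cite{LUY}, is due to Bi--Hao--He--Shi--Zhu \cite{BHHSZ} and Brendle--Wang \cite{BW}. Bi--Zhu \cite{BZ} developed it for enlargeable manifolds and cubical width inequalities, using level sets that miss the singularities. The conformal blow-up in \cite{BW} weakens the gradient term in the weighted scalar curvature, and the sharp constant of \cite{BH} depends on that term. We avoid this loss by using a family of curvature inequalities indexed by a \emph{bounded} tangent vector (Definition \ref{def:config}). This family survives the shielding and still gives the sharp constant on surfaces.

We close with two consequences of Theorem \ref{thm:main}. The first needs no assumption on the topology of the fill-in. For rectangular two-tori, the optimal bound under $R\ge0$ was found by Liu--Shi--Zhu \cite{LSZ}; see also \cite{CLSZ}.

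\begin{corollary}
\begin{enumerate}[(i)]
\item Let $(\Sigma,\gamma)$ be a flat two-torus with systole $\ell_0$. Among all compact, connected, oriented fill-ins with $R\ge-6$ and $H\ge0$, the maximum of $\int_\Sigma H$ is $\Phi(2\pi/\ell_0)\vol(\Sigma)$. The maximizers are the domains $\Omega_{\gamma,m}$ with $m$ of length $\ell_0$.
\item If $R_g\ge0$ in Theorem \ref{thm:main}, then $\int_\Sigma H_g\le2\pi\ell^{-1}\vol(\Sigma)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Poincar\'e--Lefschetz duality, every fill-in in (i) has a meridian, and $\Phi$ is strictly increasing. For (ii), apply \eqref{eqn:main} and \eqref{eqn:Phi-bounds} to $\kappa^2g$ and let $\kappa\to0$.
\end{proof}

Section \ref{sec:main} deduces Theorems \ref{thm:main} and \ref{thm:HM} from Theorem \ref{thm:systolic}, which is proved independently in Section \ref{sec:systolic}. The appendix states three results that we quote. Throughout, $\eta$ is the outward unit normal of the boundary.

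\section{Proof of Theorems \ref{thm:main} and \ref{thm:HM}}\label{sec:main}

\subsection{The Model Fill-Ins}\label{sec:model}
The $r$-derivative of the expression in \eqref{eqn:Phi} is $(n-1)r^{-n}\big(\frac{n}{2rF}-p\big)$, and $rF(r)$ increases from $0$ to $\infty$. So the maximum is attained at the unique $r>1$ with $p=\frac{n}{2rF(r)}$. Hence $\Phi$ is smooth, and for this $r$,
\begin{equation}\label{eqn:Phi-derivative}
\Phi'(p)=r^{1-n},\qquad \Phi(p)-p\,\Phi'(p)=(n-1)F(r).
\end{equation}
The lower bound in \eqref{eqn:Phi-bounds} follows by taking $r$ large in \eqref{eqn:Phi}. The first upper bound follows from $F<1-\frac12r^{-n}$ and $pr^{1-n}-\frac{n-1}2r^{-n}\le\frac12(2p/n)^n$. The second follows from the Cauchy--Schwarz inequality, as $F^2+r^{2-2n}<1$ for $r>1$.

Write $(\Sigma,\gamma)=\bR^{n-1}/\Lambda$, and let $m\in\Lambda$ be primitive of length $\ell$. Let $\Xi$ be the parallel one-form with $\Xi(m)=2\pi$ that vanishes on $m^\perp$. Define $p_0$, $r_0$ and $\gamma^\perp$ by
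\[
p_0=|\Xi|_\gamma=\frac{2\pi}\ell=\frac n{2r_0F(r_0)},\qquad \gamma=p_0^{-2}\,\Xi^2+\gamma^\perp,
\]
and put $F_0=F(r_0)$. On $\Sigma\times(1,\infty)$ consider
\begin{equation}\label{eqn:model}
g_0=\frac{dr^2}{r^2F^2}+\gamma_r,\qquad \gamma_r=\frac4{n^2}r^2F^2\,\Xi^2+\frac{r^2}{r_0^2}\gamma^\perp .
\end{equation}
Then $\gamma_{r_0}=\gamma$. On the cover $\bR^{n-1}/\bZ m=S^1\times\bR^{n-2}$ of $\Sigma$, this is the Horowitz--Myers metric. It has scalar curvature $-n(n-1)$ and extends smoothly across $r=1$ to $\bR^2\times\bR^{n-2}$ (see \cite[Remarks 1.7 and 1.8]{BH}). The group $\Lambda/\bZ m$ acts freely by rotations of $\bR^2$ combined with translations of $\bR^{n-2}$. We define $\Omega_{\gamma,m}$ to be the quotient of $\{r\le r_0\}$. Equivalently, it is the metric completion of $(\Sigma\times(1,r_0],g_0)$.

The slice $\Sigma\times\{r\}$ has principal curvature $F+\frac n{2r^nF}$ in the direction of $m$, and $F$ in the orthogonal directions. Its mean curvature is therefore
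\[
H_0(r)=(n-1)F+\frac n{2r^nF}.
\]
Since $H_0(r_0)=\Phi(p_0)$, the domain $\Omega_{\gamma,m}$ attains equality in \eqref{eqn:main}.

\subsection{An Energy Inequality with Corners}
From now on $\Omega$ has meridian $m$, and $\Xi$ is as above. Fix $\phi_0\in C^\infty(\Omega)$ with $\phi_0=0$ and $\p_\eta\phi_0>0$ on $\Sigma$.

\begin{lemma}\label{lem:pointwise}
No metric $\tilde g$ on $\Omega$ satisfies both $R_{\tilde g}\ge-n(n-1)$ in $\Omega$ and $H_{\tilde g}>\Phi(|\Xi|_{\tilde g})$ on $\Sigma$. Here the norm is taken in the induced metric.
\end{lemma}

\begin{proof}
Choose a homomorphism $H_1(\Omega;\bZ)\to\bZ^{n-2}$ whose pull-back to $H_1(\Sigma;\bZ)$ has kernel $\bZ m$, and realize it by a map $\vartheta:\Omega\to T^{n-2}$. The classes of $\Xi,d\vartheta_1,\dots,d\vartheta_{n-2}$ form a basis of $H^1(\Sigma;\bR)$, so their product is nonzero. A loop $\alpha$ as in Theorem \ref{thm:systolic} is homologous to a nonzero multiple of $m$, so $\int_\alpha|\Xi|_{\tilde g}\,ds\ge2\pi$. Now apply that theorem with $p=|\Xi|_{\tilde g}$.
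\end{proof}

The next proposition contains Theorem \ref{thm:HM}. The perturbation of the slices in its proof is taken from \cite{BH} and \cite{Wang}.

\begin{proposition}\label{prop:energy}
Let $\gamma$ be a flat metric on $\Sigma$ in which $m$ has length $\ell$, and let $\bar g=r^{-2}dr^2+r^2\gamma$. Let $g$ be a metric on $\Omega$, and let $g_+$ be a metric on $\Sigma\times[r_1,\infty)$ with
\[
g_+=\bar g+2a\,r^{-n-2}dr^2+r^{2-n}Q+e,\qquad|e|_{\bar g}+|\bar De|_{\bar g}=o(r^{-n}),
\]
where the function $a$ and the tensor $Q$ on $\Sigma$ are $C^1$. Suppose that $g$ and $g_+$ have scalar curvature at least $-n(n-1)$ and induce the same metric on $\p\Omega=\Sigma\times\{r_1\}$. Suppose also that $H_{g_+}\le H_g$ there, with both normals pointing toward infinity. Then
\[
\int_\Sigma\Big(2(n-1)a+n\tr_\gamma Q+\Big(\frac{4\pi}{n\ell}\Big)^n\Big)d\vol_\gamma\ge0.
\]
\end{proposition}

\begin{proof}
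Let $b=(n-1)a+\frac n2\tr_\gamma Q$, and let $\bar b$ be its average. Suppose that $\bar b+\frac12(\frac{4\pi}{n\ell})^n=-2\beta<0$. Choose $f\in C^\infty(\Sigma)$ with $|\lp_\gamma f+b-\bar b|\le\beta$. Write $s=\log r$, and for large $\lambda$ consider the graph $\Sigma_\lambda=\{s=\log\lambda+\lambda^{2-n}f\}$. Its $\bar g$-unit normal is the restriction of
\[
\frac{\p_s-\lambda^{2-n}e^{-2s}\gd^\gamma f}{\sqrt{1+\lambda^{4-2n}e^{-2s}|\gd^\gamma f|^2}}.
\]
Taking the divergence and using $n\ge3$, we find that its $\bar g$-mean curvature is $n-1-\lambda^{-n}\lp_\gamma f+o(\lambda^{-n})$.

The difference $g_+-\bar g$ is $O(\lambda^{-n})$ in $C^1$ along $\Sigma_\lambda$. The normal and the second fundamental form of $\Sigma_\lambda$ differ by $o(1)$ from those of the slices $\{s=\mathrm{const}\}$. So, up to $o(\lambda^{-n})$, passing from $\bar g$ to $g_+$ changes the mean curvature of $\Sigma_\lambda$ by the same amount as that of a slice, namely by $-\lambda^{-n}b$. Thus
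\[
H_{\Sigma_\lambda}\ge n-1+\lambda^{-n}\Big(\frac12\Big(\frac{4\pi}{n\ell}\Big)^n+\beta+o(1)\Big).
\]
On $\Sigma_\lambda$ we have $|\Xi|=(1+o(1))\frac{2\pi}{\lambda\ell}$. By \eqref{eqn:Phi-bounds}, we can fix $\lambda$ so that $H>\Phi(|\Xi|)$ on $\Sigma_\lambda$. This remains true for $c^2g_+$ with some constant $c>1$.

Replace $g$ by $e^{2t\phi_0}g$ with $t>0$ small. This keeps the boundary metric, makes the inequality $H_{g_+}\le H_g$ strict, and keeps $R>-c^2n(n-1)$. Lemma \ref{lem:gluing} now gives a smooth metric on the region enclosed by $\Sigma_\lambda$ that has $R>-c^2n(n-1)$ and equals $g_+$ near $\Sigma_\lambda$. Multiplying it by $c^2$ contradicts Lemma \ref{lem:pointwise}.
\end{proof}

\subsection{The Quasi-Spherical Extension}
Let $g$ be as in Theorem \ref{thm:main}. For a positive function $u$ on $\Sigma\times[r_0,\infty)$, put
\[
g_u=\frac{u^2\,dr^2}{r^2F^2}+\gamma_r,\qquad q=r^nFH_0=(n-1)r^n-\frac{n-2}2 .
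\]
The slices of $g_u$ are flat. Their second fundamental form is $u^{-1}A_0$, where $A_0$ is that of the model. The variation formula for the mean curvature and the Gauss equation give
\[
rF\,\p_r(u^{-1}H_0)=-\lp_{\gamma_r}u-\tfrac12R_{g_u}u-\tfrac12(|A_0|^2+H_0^2)u^{-1}.
\]
Subtract $u^{-1}$ times the same identity for $g_0$. We see that $R_{g_u}=-n(n-1)$ if and only if
\begin{equation}\label{eqn:flow}
q\,r^{1-n}\,\p_ru=u^2\lp_{\gamma_r}u+\tfrac{n(n-1)}2(u-u^3).
\end{equation}
Since $q'=n(n-1)r^{n-1}$, this can be rewritten as
\begin{equation}\label{eqn:monotone}
\p_r\big(q(1-u^{-1})\big)=r^{n-1}\Big(\lp_{\gamma_r}u-\frac{n(n-1)}2\,\frac{(u-1)^2}u\Big).
\end{equation}

\begin{lemma}\label{lem:flow}
For any smooth positive initial value at $r_0$, equation \eqref{eqn:flow} has a positive solution on $\Sigma\times[r_0,\infty)$. The function $\psi=q(u-1)$ converges in $C^2(\Sigma)$ to a limit $\psi_\infty$ as $r\to\infty$, and $r\p_r\psi=O(r^{-2})$.
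\end{lemma}

\begin{proof}
The functions $(1+C/q)^{-1/2}$ with $C>-q(r_0)$ solve \eqref{eqn:flow} and take every positive value at $r_0$. By the maximum principle, $u$ stays between two of them. So the equation remains uniformly parabolic on bounded intervals, the solution exists for all $r$ by standard theory \cite{Lieberman}, and $u$, $u^{-1}$ and $\psi$ are bounded.

Put $t=-\frac12r^{-2}$ and $\hat\gamma=r^{-2}\gamma_r$. Then
\[
\p_t\psi=\frac{r^n}q\,u^2\lp_{\hat\gamma}\psi-\frac{n(n-1)}2\,\frac{r^{n+2}}{q^2}\,(u+2)\psi^2 .
\]
This equation is uniformly parabolic up to $t=0$, and the last term is bounded. The Krylov--Safonov estimate gives a H\"older bound for $\psi$ up to $t=0$. The coefficients and the last term are smooth functions of $\psi$ and $r^{-1}=\sqrt{-2t}$, so they are H\"older continuous too. Schauder estimates then bound $\psi$ in $C^{2+\alpha,1+\alpha/2}$ up to $t=0$. This gives both assertions.
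\end{proof}

\begin{proposition}\label{prop:inequality}
Inequality \eqref{eqn:main} holds. If it is an equality, then $H_g\equiv\Phi(p_0)$.
\end{proposition}

\begin{proof}
Assume first that $H_g>0$. Solve \eqref{eqn:flow} with $u(\cdot,r_0)=\Phi(p_0)/H_g$, so that the mean curvatures of $g$ and $g_u$ agree along $\Sigma$. By Lemma \ref{lem:flow}, Proposition \ref{prop:energy} applies to $g_+=g_u$, with the flat metric $\gamma_\infty=\frac4{n^2}\Xi^2+r_0^{-2}\gamma^\perp$ and
\[
a=\frac{\psi_\infty}{n-1}+\frac12,\qquad Q=-\frac4{n^2}\Xi^2 .
\]
Here $\tr_{\gamma_\infty}Q=-1$, and $m$ has $\gamma_\infty$-length $4\pi/n$. The conclusion is $\int_\Sigma\psi_\infty\ge0$. Now integrate \eqref{eqn:monotone}, noting that $q(1-u^{-1})\to\psi_\infty$. This gives
\begin{equation}\label{eqn:defect}
r_0^nF_0\int_\Sigma(\Phi(p_0)-H_g)\,d\vol_\gamma\ge\frac{n(n-1)}2\int_{r_0}^\infty\!\!\int_\Sigma r^{n-1}D\,d\vol_\gamma\,dr,
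\end{equation}
where $D=(u-1)^2/u\ge0$. This proves \eqref{eqn:main} when $H_g>0$.

Next, let $\chi\in C^\infty(\Sigma)$. Multiply \eqref{eqn:monotone} by $(r_0+1-r)\chi$ and integrate by parts over $\Sigma\times[r_0,r_0+1]$. Since $|u-1|+|1-u^{-1}|=\sqrt{D^2+4D}$, we obtain
\begin{equation}\label{eqn:weak}
\Big|\int_\Sigma\chi\,(\Phi(p_0)-H_g)\Big|\le C\int_{r_0}^{r_0+1}\!\!\int_\Sigma\big(D+\sqrt D\big).
\end{equation}
The constant depends only on $n$, $\chi$, $m$ and $\gamma$, and is locally uniform under scaling of $\gamma$.

If only $H_g\ge0$, choose constants $c_j\to1$ such that the metrics $g_j=c_j^2e^{2\phi_0/j}g$ have $R\ge-n(n-1)$. They have flat boundary and positive mean curvature, and they converge smoothly to $g$. Hence \eqref{eqn:main} holds for $g$. If it is an equality, then both sides of \eqref{eqn:defect} for $g_j$ tend to zero. By \eqref{eqn:weak} for $g_j$, we get $\int_\Sigma\chi(\Phi(p_0)-H_g)=0$ for all $\chi$.
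\end{proof}

\subsection{The Equality Case}
In this subsection we assume that $H_g\equiv\Phi(p_0)$. Let $e_1$ be the parallel unit field on $\Sigma$ in the direction of $m$, and let $A$ be the second fundamental form of $\Sigma$.

\begin{lemma}\label{lem:static}
There is a smooth function $V>0$ on $\Omega$ with
\begin{equation}\label{eqn:static}
\gd^2V=V(\Ric+ng),\qquad\lp V=nV,
\end{equation}
and with $V=r_0$ and $\p_\eta V=F_0V$ on $\Sigma$. Moreover, $A=F_0\gamma+p_0r_0^{1-n}e_1^\flat\otimes e_1^\flat$.
\end{lemma}

\begin{proof}
Let $\cB(\tilde g)=H_{\tilde g}-\Phi(|\Xi|_{\tilde g})$, so that $\cB(g)=0$. Write $R'$ and $\cB'$ for the linearizations at $g$. There is no symmetric tensor $\dot g$ with
\begin{equation}\label{eqn:forbidden}
R_g+n(n-1)+R'(\dot g)>0\ \text{ on }\Omega,\qquad\cB'(\dot g)>0\ \text{ on }\Sigma,
\end{equation}
since $g+t\dot g$ would then contradict Lemma \ref{lem:pointwise} for small $t>0$. By \eqref{eqn:Phi-derivative},
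\[
R'(2\phi g)=-2(n-1)\lp\phi-2R_g\phi,\qquad\cB'(2\phi g)=(n-1)(\p_\eta\phi-F_0\phi).
\]
Let $V>0$ be the first eigenfunction of the first operator under the boundary condition $\p_\eta V=F_0V$, and let $\lambda_1$ be the eigenvalue. If $\lambda_1\ne0$, then $\phi=\lambda_1V+t\phi_0$ with $t>0$ small gives \eqref{eqn:forbidden}. So $\lambda_1=0$.

Now consider the affine functional
\[
I(\dot g)=\int_\Omega V\big(R_g+n(n-1)+R'(\dot g)\big)+2\int_\Sigma V\cB'(\dot g).
\]
By the Fredholm alternative, adding a suitable $2\phi g$ to $\dot g$ makes both expressions in \eqref{eqn:forbidden} equal to the constant $I(\dot g)/(\int_\Omega V+2\int_\Sigma V)$. Hence $I(\dot g)\le0$ for all $\dot g$. It follows that $R_g=-n(n-1)$, so $\lp V=nV$, and that the linear part of $I$ vanishes. By the standard formulas for the variations of $R$ and $H$, this linear part is
\[
\int_\Omega\langle\gd^2V-(\lp V)g-V\Ric,\dot g\rangle+\int_\Sigma\big\langle(\p_\eta V)\gamma-VA+p_0\Phi'(p_0)V\,e_1^\flat\otimes e_1^\flat,\ \dot g\big\rangle.
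\]
This gives \eqref{eqn:static} and the formula for $A$.

Along $\Sigma$, the $(\eta,\eta)$-component of \eqref{eqn:static} says that $\lp_\gamma V=-(F_0H_g+\Ric(\eta,\eta))V$. The coefficient is constant by the Gauss equation. Since $V>0$, integration shows that it is zero. So $V$ is constant on $\Sigma$, and we normalize this constant to be $r_0$.
\end{proof}

\begin{lemma}\label{lem:parallel}
There are one-forms $\omega_1,\dots,\omega_{n-2}$ on $\Omega$ that are parallel and orthonormal for $V^{-2}g$. They annihilate $\gd V$, and along $\Sigma$ they annihilate $\eta$ and $e_1$.
\end{lemma}

\begin{proof}
By solving a Neumann problem, we can represent any class in $H^1(\Omega;\bR)$ by a closed form $\omega$ with $\dv(V^2\omega)=0$ and $\omega(\eta)=0$. Put
\[
T=\gd\omega+V^{-1}(dV\otimes\omega+\omega\otimes dV),\qquad Y=V^2\omega^\sharp .
\]
The symmetric part of $\gd Y$ is $V^2T$. From $\dv\gd\omega=d(\dv\omega)+\Ric(\omega^\sharp,\cdot)$ and $\dv\omega=-2V^{-1}\omega(\gd V)$, we compute
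\[
\dv(VT)=\big(V\Ric-\gd^2V+(\lp V)g\big)(\omega^\sharp,\cdot)=0 .
\]
Therefore
\[
\int_\Omega V^3|T|^2=\int_\Sigma VT(Y,\eta)=\int_\Sigma V^3\big(F_0|\omega|^2-A(\omega^\sharp,\omega^\sharp)\big)=-p_0r_0^{1-n}\int_\Sigma V^3\omega(e_1)^2 .
\]
So $T=0$ and $\omega(e_1)=0$. In particular, $Y$ is a Killing field tangent to $\Sigma$. The function $Y(V)$ solves $(\lp-n)Y(V)=0$ and vanishes on $\Sigma$, so it vanishes identically. The covariant derivative of $\omega$ for $V^{-2}g$ is $T-V^{-1}\omega(\gd V)g=0$. Finally, $\dim H^1(\Omega;\bR)\ge n-2$ because $\Omega$ has a meridian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:model} and Proposition \ref{prop:inequality}, it remains to identify $(\Omega,g)$ when $H_g\equiv\Phi(p_0)$.

Let $\cD=\bigcap_i\ker\omega_i$. By Lemma \ref{lem:parallel}, $g$ is locally a warped product $g_2+V^2\sum_i\omega_i^2$. Here $g_2$ is a metric on a surface tangent to $\cD$, and $V$ is a function on that surface. On $\cD^\perp$ we have $\gd^2V=V^{-1}|\gd V|^2g$. On $\cD$ we have $\Ric=K_{g_2}g_2-(n-2)V^{-1}\gd^2V$. So \eqref{eqn:static} shows that $\gd^2V|_{\cD}$ is a multiple of $g_2$, and taking the trace gives
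\begin{equation}\label{eqn:hessian}
\gd^2V|_{\cD}=\tfrac12\big(nV-(n-2)V^{-1}|\gd V|^2\big)g_2 .
\end{equation}
Consequently $V^n-V^{n-2}|\gd V|^2$ is constant. Its boundary value is $r_0^n(1-F_0^2)=1$. Thus $V\ge1$ and $|\gd V|=VF(V)$.

By the maximum principle, $V<r_0$ in the interior. The minimum of $V$ is attained in the interior, so it equals $1$. The flow of $\gd V/|\gd V|^2$ therefore identifies $\{V>1\}$ with $\Sigma\times(1,r_0]$, with $V=r$. This flow preserves the forms $\omega_i$, so
\[
g=\frac{dr^2}{r^2F^2}+\beta_r+r^2\sum_i\omega_i^2,\qquad \beta_{r_0}=p_0^{-2}\Xi^2,\qquad r_0^2\sum_i\omega_i^2=\gamma^\perp .
\]
The factor in \eqref{eqn:hessian} equals $\frac12(r^2F^2)'$, which gives $\p_r\beta_r=\frac{(r^2F^2)'}{r^2F^2}\beta_r$. Hence $g=g_0$ on $\{V>1\}$.

Along $\{V=1\}$ we have $\gd^2V|_\cD=\frac n2g_2$, so this set is a submanifold of codimension two. Thus $\Omega$ is the metric completion of $\{V>1\}$, which is $\Omega_{\gamma,m}$.
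\end{proof}

\section{Proof of Theorem \ref{thm:systolic}}\label{sec:systolic}

\subsection{The Inductive Statement}
Fix $n\ge3$. For a function $\vp$ on a Riemannian manifold $M$, write
\[
P_M(\vp)=R_M-2\lp\vp-|\gd\vp|^2 .
\]
We will slice $n-2$ times, with prescribed mean curvatures of the form $h_i/\tau$. These become infinite where $\tau$ vanishes, which makes the region outside $\supp\tau$ irrelevant.

\begin{definition}\label{def:config}
Let $2\le k\le n$. A \emph{$k$-configuration} is an oriented Riemannian $k$-manifold $M$ with boundary, possibly incomplete or disconnected, together with smooth maps $\vp:M\to\bR$ and $h:M\to\bR^{k-2}$, a smooth compactly supported function $\tau\ge0$, and a closed one-form $\Xi$ and a positive continuous function $p$ on $\p M$. We require the following.
\begin{enumerate}[(i)]
\item $|h|$ is bounded away from zero outside a compact set, and we have $\int_{\p M\cap h^{-1}(y)}\Xi\ne0$ for small regular values $y$ of $h|_{\p M}$.
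\item $\int_\alpha p\,ds\ge2\pi$ for every loop $\alpha$ in $\p M$ with $\int_\alpha\Xi\ne0$.
\item $H_{\p M}+\p_\eta\vp>\Phi(p)$ on $\p M$.
\item For every tangent vector $X$ with $|X|^2\le(n-1)^2\tau^2+|h|^2$,
\begin{align*}
\cE(X):={}&\tau^2\big(P_M(\vp)+n(n-1)\big)+\frac{|\tau\gd\vp-X|^2}{k-1}-\frac{|X|^2}{n-1}\\
&+|h|^2-2\tau\sum_i|\gd h_i|-2|h||\gd\tau|>0 .
\end{align*}
\end{enumerate}
\end{definition}

If $|h|\ge c$ outside a compact set, then $h$ is proper over the ball $\{|y|<c\}$. By Stokes' theorem, the integral in (i) is then the same for all regular values in this ball. For $k=2$, condition (i) means that $M$ is compact and $\int_{\p M}\Xi\neq0$.

\begin{lemma}\label{lem:start}
A counterexample to Theorem \ref{thm:systolic} gives an $n$-configuration.
\end{lemma}

\begin{proof}
After scaling $g$ up slightly, and $p$ down accordingly, we have $R\ge-n(n-1)+\delta$ for some $\delta>0$, and still $H>\Phi(p)$. Pull back the covering $\bR^{n-2}\to T^{n-2}$ by $\vartheta$. We obtain a cover of $M$ with a proper map $\tilde\vartheta$ to $\bR^{n-2}$ whose differential is bounded. On this cover take $\vp=0$, $h=\ve\tilde\vartheta$ and $\tau=\chi(h)$, where $\chi\ge0$ is a fixed compactly supported function equal to $1$ on the unit ball. Conditions (i)--(iii) follow from the hypotheses. In (iv) the terms involving $X$ cancel, so $\cE\ge\min\{\delta,1\}-C\ve>0$ for small $\ve$.
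\end{proof}

We will use the weighted form of the Schoen--Yau rearrangement. Let $\Gamma\subset M$ be a smooth hypersurface with unit normal $\nu$ that meets $\p M$ orthogonally along $\p\Gamma$, and let $f\in C^\infty(M)$. We call $\Gamma$ \emph{$f$-stable} if $H_\Gamma+\p_\nu\vp=f$ and
\[
\int_\Gamma e^\vp\big(|\gd^\Gamma v|^2-Jv^2\big)-\int_{\p\Gamma}e^\vp A_{\p M}(\nu,\nu)v^2\ge0
\]
for all $v\in C_c^\infty(\Gamma)$, where $J=\Ric(\nu,\nu)+|A_\Gamma|^2-\gd^2\vp(\nu,\nu)+\p_\nu f$. The support of $v$ may meet $\p\Gamma$. These are the first and second variation conditions for the functional \eqref{eqn:bubble} below.

\begin{lemma}\label{lem:SY}
Let $\Gamma$ be $f$-stable, and let $M'\subset\Gamma$ be open and relatively compact. Then there is a smooth function $v>0$ on $M'$ such that
\[
P_\Gamma(\vp+\log v)\ge P_M(\vp)+f^2+|A_\Gamma|^2+2\p_\nu f+|\gd^\Gamma\log v|^2
\]
on $M'$, and $H_{\p\Gamma}+\p_\eta(\vp+\log v)=H_{\p M}+\p_\eta\vp$ on $M'\cap\p\Gamma$.
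\end{lemma}

\begin{proof}
On each component of $M'$, let $v\ge0$ be a first eigenfunction of the above quadratic form on the $H^1$-closure of the compactly supported smooth functions. It is smooth up to $M'\cap\p\Gamma$ and satisfies
\[
-\lp_\Gamma v-\langle\gd^\Gamma\vp,\gd^\Gamma v\rangle\ge Jv,\qquad\p_\eta v=A_{\p M}(\nu,\nu)v .
\]
It is positive by the strong maximum principle and the Hopf lemma. The boundary identity follows from $H_{\p\Gamma}=H_{\p M}-A_{\p M}(\nu,\nu)$.

The Gauss equation and the identity $\lp\vp=\lp_\Gamma\vp+\gd^2\vp(\nu,\nu)+H_\Gamma\p_\nu\vp$ give
\[
2J=P_M(\vp)-P_\Gamma(\vp)+f^2+|A_\Gamma|^2+2\p_\nu f .
\]
The differential inequality gives $P_\Gamma(\vp+\log v)\ge P_\Gamma(\vp)+2J+|\gd^\Gamma\log v|^2$. Combining the two proves the lemma.
\end{proof}

\subsection{The Two-Dimensional Case}
The following argument is that of Brendle and Hung \cite[Sections 2 and 3]{BH}. We give it because our hypothesis is weaker than theirs.

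\begin{proposition}\label{prop:surface}
There is no $2$-configuration.
\end{proposition}

\begin{proof}
Here $h=0$, so (iv) with $X=0$ forces $\tau>0$. Dividing (iv) by $\tau^2$, we get
\begin{equation}\label{eqn:2D}
P_M(\vp)+n(n-1)+|\gd\vp-X|^2-\frac{|X|^2}{n-1}>0\qquad\text{whenever }|X|\le n-1 .
\end{equation}
We replace $M$ by a component with $\int_{\p M}\Xi\ne0$.

\emph{Case 1: $\p M$ is connected.} Let $\rho$ be the distance to $\p M$, let $l=\max\rho$, and put
\[
G(s)=\cosh^{\frac{2(n-1)}n}\Big(\frac{ns}2\Big),\qquad U=G(l-\rho).
\]
Then $G'/G=(n-1)\tanh(ns/2)$ and $2G''/G=n(n-1)+\frac{n-2}{n-1}(G'/G)^2$. Taking $X=\gd\log U$ in \eqref{eqn:2D} gives
\[
UK-\dv(U\gd\vp)+G''(l-\rho)>0
\]
almost everywhere, where $K$ is the Gauss curvature. With $L$ as in Lemma \ref{lem:Fiala},
\begin{align*}
\int_MG''(l-\rho)&=\int_0^lG''(l-s)L(s)\,ds\le G'(l)|\p M|+\int_0^lG'(l-s)L'(s)\,ds\\
&\le G'(l)|\p M|-2\pi\chi(M)(G(l)-1)+\int_M(G(l)-U)K .
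\end{align*}
We combine these two inequalities with the Gauss--Bonnet theorem and $\chi(M)\le1$. Writing $r=\cosh^{2/n}(nl/2)$, we obtain
\[
\int_{\p M}(H_{\p M}+\p_\eta\vp)\le(n-1)F(r)|\p M|+2\pi r^{1-n}.
\]
By (ii), $2\pi\le\int_{\p M}p$. So the right side is at most $\int_{\p M}\Phi(p)$, contradicting (iii).

\emph{Case 2: $\p M$ is disconnected.} Let $\Gamma$ be a shortest curve for $e^{2\vp}g$ among those joining two different boundary components. It is $0$-stable. Parametrize it by $g$-arclength with unit tangent $\mathbf t$. Take $v$ from Lemma \ref{lem:SY} and put $z=(\vp+\log v)'$. Since $|A_\Gamma|=|\p_\nu\vp|$, that lemma reads
\[
-2z'-z^2\ge P_M(\vp)+|\gd\vp-z\mathbf t|^2 .
\]
By \eqref{eqn:2D}, $z'<0$ wherever $z=n-1$. On the other hand, (iii) and \eqref{eqn:Phi-bounds} show that $z$ starts below $-(n-1)$ and ends above $n-1$. This is a contradiction.
\end{proof}

\subsection{Shielding a Small Set}
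As in \cite{BW}, we build the superharmonic function in the ambient manifold. A finite sum of kernels suffices here, so only a bound on the Hausdorff dimension of the singular set is needed.

\begin{lemma}\label{lem:shield}
Let $M$ be a Riemannian manifold with boundary of dimension $k\ge8$. Let $S\subset M$ be compact with $\mathcal H^{k-7}(S)=0$, let $O$ be an open neighborhood of $S$, and let $L\ge1$. Then there are smooth functions $w\ge1$ and $0\le\zeta_1\le1$ on $M$ such that:
\begin{enumerate}[(a)]
\item $w=\zeta_1=1$ outside $O$, $\zeta_1=0$ near $S$, and $\p_\eta w=0$ on $\p M$;
\item $w^{1/3}\ge L(1+|\gd\zeta_1|)$ on $\supp(1-\zeta_1)$;
\item $\tr_\Pi\gd^2w+L|\gd w|+L(w-1)\le L^{-1}$ for every tangent hyperplane $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many charts compactly contained in $O$. Each is a ball $\{|x|<4\rho\}$ or a half-ball $\{|x|<4\rho,\ x_k\ge0\}$ with $\rho\le1$, and the subsets $\{|x|<\rho\}$ cover $S$. In the half-balls we use Fermi coordinates, so that $\eta=-\p_k$. We may assume that $g_{ij}$ is as close to $\delta_{ij}$ as we wish.

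For $|y|<\rho$ and $0<r<\rho$, let $\varrho_y=(r^2+|x-y|^2)^{1/2}$. The trace of the Euclidean Hessian of $\varrho_y^{4-k}$ over any hyperplane is at most
\[
(k-4)\big((k-2)-(k-1)\big)\varrho_y^{2-k}=-(k-4)\varrho_y^{2-k}.
\]
Hence, for the metric $g$,
\[
\tr_\Pi\gd^2\varrho_y^{4-k}\le-\varrho_y^{2-k}+C\varrho_y^{3-k},\qquad|\gd\varrho_y^{4-k}|\le C\varrho_y^{3-k}.
\]
Fix a radial cutoff $\chi\ge0$ supported in the chart and equal to $1$ on $\{|x|\le3\rho\}$. In a ball, let $\mathcal K_{y,r}=\chi\varrho_y^{4-k}$. In a half-ball, let $\mathcal K_{y,r}=\chi(\varrho_y^{4-k}+\varrho_{y^*}^{4-k})$, where $y^*$ is the reflection of $y$ in $\{x_k=0\}$. Then $\p_\eta\mathcal K_{y,r}=0$. Since the negative term above dominates where $\varrho_y$ is small,
\begin{equation}\label{eqn:kernel}
\tr_\Pi\gd^2\mathcal K_{y,r}+L|\gd\mathcal K_{y,r}|+L\mathcal K_{y,r}\le C_L,
\end{equation}
with $C_L$ independent of $y$ and $r$.

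Cover $S$ by finitely many coordinate balls $B(y_j,r_j)$ of this kind, and for a constant $\Theta>0$ put
\[
w=1+\Theta\sum_jr_j^{k-7}\mathcal K_{y_j,r_j}.
\]
Choose cutoffs $0\le\chi_j\le1$ supported in $B(y_j,2r_j)$, equal to $1$ on $B(y_j,r_j)$, with $|\gd\chi_j|\le C/r_j$. Let $\zeta_1=\chi_*(\sum_j\chi_j^3)$, where $\chi_*$ is a fixed cutoff with $\chi_*(0)=1$ and $\chi_*=0$ on $[1,\infty)$. Then (a) holds.

On $B(y_j,2r_j)$ we have $r_j^{k-7}\mathcal K_{y_j,r_j}\ge C^{-1}r_j^{-3}$. So $w\ge\Theta/C$ on $\supp(1-\zeta_1)$. Also, $\sum_j\chi_j^3\le1$ wherever $\gd\zeta_1\neq0$, so H\"older's inequality gives
\[
|\gd\zeta_1|\le C\sum_j\chi_j^2|\gd\chi_j|\le C\Big(\sum_j|\gd\chi_j|^3\Big)^{1/3}\le C(w/\Theta)^{1/3}
\]
at such points. These constants do not depend on the covering. Thus (b) holds once $\Theta$ is fixed large enough. Finally, since $\mathcal H^{k-7}(S)=0$, we can choose the covering with $\Theta C_L\sum_jr_j^{k-7}\le L^{-1}$. Then (c) follows from \eqref{eqn:kernel}.
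\end{proof}

\subsection{The Descent}

\begin{proposition}\label{prop:descent}
Let $3\le k\le n$. If there is a $k$-configuration, then there is a $(k-1)$-configuration.
\end{proposition}

\begin{proof}
Write $d=k-1$. Choose open sets $N_0\Subset N_1\Subset N_2\Subset M$ and $c>0$ such that $\supp\tau\subset N_0$ and $|h|\ge4c$ outside $N_0$. Put $T=\overline{N_1}\setminus N_0$. Fix a cutoff $\zeta_0\in C_c^\infty(N_1)$ with values in $[0,1]$ that equals $1$ on $N_0$.

By compactness, there are $\delta,\ve_0\in(0,1)$ with the following property. If we add a constant $\ve\in[0,\ve_0]$ to $\tau$ and translate $h$ by a vector of length at most $\ve_0$, then (iv) still holds on $\overline{N_1}$, with $\cE\ge\delta$. Below we take $\ve\in(0,\ve_0]$ small, and in particular so that
\begin{equation}\label{eqn:eps}
\ve\sup|\gd\zeta_0|\le c/8 .
\end{equation}

\emph{Step 1: the $\mu$-bubble.} Let $\tau_\ve=\tau+\ve$ and $f=h_1/\tau_\ve$. By compactness and lower semicontinuity in $BV_{\mathrm{loc}}$, there is a set $E\subset N_2$ that minimizes
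\begin{equation}\label{eqn:bubble}
\int_{\p^*E\cap(N_2\setminus\p M)}e^\vp-\int_Efe^\vp .
\end{equation}
No constraint is imposed on $E$. Let $\Gamma$ be the closure in $N_2$ of $\p^*E\cap(N_2\setminus\p M)$, and let $\Greg$ be its regular part as in Lemma \ref{lem:regularity}. Then $\Greg$ is $f$-stable for the normal $\nu$ pointing out of $E$.

We claim that for small $\ve$, up to null sets,
\begin{equation}\label{eqn:barrier}
\begin{aligned}
&E\text{ contains a neighborhood of }T\cap\{h_1\ge c\},\\
&E\text{ misses a neighborhood of }T\cap\{h_1\le-c\}.
\end{aligned}
\end{equation}
Let $x\in T$ with $h_1(x)\ge c$. There is a small $\rho_0>0$, independent of $x$ and $\ve$, such that $B_{\rho_0}(x)\Subset N_2$ and $f\ge c/(2\ve)$ on this ball. Let $b(\rho)$ be the weighted volume of $B_\rho(x)\setminus E$, and let $a(\rho)$ be the weighted area of $\Gamma\cap B_\rho(x)$. Comparing $E$ with $E\cup B_\rho(x)$ gives
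\[
a(\rho)+\frac c{2\ve}\,b(\rho)\le b'(\rho)\qquad\text{for almost every }\rho<\rho_0 .
\]
The relative isoperimetric inequality then yields $b^{(k-1)/k}\le C(a+b')\le2Cb'$. Suppose that $b(\rho)>0$ for all $\rho>0$. Then $b(\rho_0/2)$ has a positive lower bound independent of $x$ and $\ve$, while $b(\rho_0)\ge e^{c\rho_0/(4\ve)}b(\rho_0/2)$. This is impossible for small $\ve$. The second statement in \eqref{eqn:barrier} follows in the same way, using the complement of $E$.

\emph{Step 2: the new map.} The set $S=(\Gamma\setminus\Greg)\cap\overline{N_1}$ is compact. It is empty if $k\le7$, and has dimension at most $k-8$ otherwise. So its image under $(h_2,\dots,h_{k-2})$ is a null set in $\bR^{k-3}$. By Sard's theorem, there is $y\in\bR^{k-3}$ with $|y|<\min\{c,\ve_0\}$ such that
\[
h'=(h_2,\dots,h_{k-2})-y
\]
has no zero on $S$, and $0$ is a regular value of $h'$ on both $\p M$ and $\p\Greg$. By \eqref{eqn:barrier}, $|h_1|<c$ on $\Gamma\cap T$. Hence
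\begin{equation}\label{eqn:outer}
|h'|\ge2c\quad\text{on }\Gamma\cap T .
\end{equation}
(For $k=3$ we have $h'=0$, and this says that $\Gamma\cap T$ is empty.)

Consider the oriented surface $Z=\p M\cap N_1\cap\{h'=0\}$. It misses $S$ and meets $\Gamma$ transversally. Let $t\in(-c,c)$ be a regular value of $h_1|_Z$. On $Z\setminus N_0$ we have $|h_1|>c$. So by \eqref{eqn:barrier}, the regions $Z\cap E$ and $Z\cap\{h_1>t\}$ agree outside the compact set $Z\cap\overline{N_0}$. Stokes' theorem gives
\begin{equation}\label{eqn:degree}
\int_{Z\cap\Gamma}\Xi=\pm\int_{\p M\cap h^{-1}(t,y)}\Xi\ne0 .
\end{equation}

\emph{Step 3: the bounded terms.} At a point of $\Greg\cap N_1$, let $X$ be tangent to $\Gamma$ with $|X|^2\le(n-1)^2\tau_\ve^2+|h'|^2$. For $\lambda\in[0,1]$ define
\begin{align*}
B(\lambda)={}&\lambda^2\Big[\tau_\ve^2\big(P_M(\vp)+n(n-1)\big)+h_1^2+\frac{(h_1-\tau_\ve\p_\nu\vp)^2}d+2\tau_\ve\p_\nu h_1-2h_1\p_\nu\tau\Big]\\
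&+\frac{|\lambda\tau_\ve\gd^\Gamma\vp-X|^2}d-\frac{|X|^2}{n-1}+|h'|^2-2\lambda\tau_\ve\sum_{i\ge2}|\gd h_i|-2\lambda|h'||\gd^\Gamma\tau| .
\end{align*}
The vector $X+h_1\nu$ is admissible in (iv) for the data $\tau_\ve$ and $(h_1,h')$. Moreover,
\[
|h_1||\p_\nu\tau|+|h'||\gd^\Gamma\tau|\le|(h_1,h')|\,|\gd\tau| .
\]
Comparing terms, we find that $B(1)\ge\cE(X+h_1\nu)\ge\delta$. Since $d\le n-1$, we also have $B(0)\ge|h'|^2$.

The coefficients of $B$ involve only $\nu$, $X$ and smooth functions on $\overline{N_1}$. On $T$ we have $\tau_\ve=\ve$ and $\gd\tau=0$. So there is a constant $C_0$, independent of $\ve$, $y$ and $E$, such that
\begin{equation}\label{eqn:B}
\begin{gathered}
B(\lambda)\ge\delta-C_0(1-\lambda),\qquad B(\lambda)\ge|h'|^2-C_0\lambda,\\
B(\lambda)\ge|h'|^2-C_0\ve\quad\text{on }T .
\end{gathered}
\end{equation}
Our last requirement on $\ve$ is that $C_0\ve\le c^2$. From now on $\ve$, $E$ and $y$ are fixed. Choose $c_1\in(0,2c]$ and a neighborhood $O$ of $S$ in $M$ on which $|h'|\ge c_1$. Then choose $\lambda_0\in(0,1)$ with $C_0\lambda_0\le c_1^2/4$.

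\emph{Step 4: the new configuration.} Let $L$ be large. Below, $C$ denotes constants independent of $L$. If $k\ge8$, take $w$ and $\zeta_1$ from Lemma \ref{lem:shield}. If $k\le7$, take $w=\zeta_1=1$. Put $\zeta=\zeta_0\zeta_1$. Then $\Gamma\cap\supp\zeta$ is a compact subset of $\Greg\cap N_1$. Let $M'$ be a relatively compact open neighborhood of it in $\Greg\cap N_1$, and take $v$ from Lemma \ref{lem:SY}. We equip $M'$ with the induced metric, the restrictions of $h'$, $\Xi$ and $p$, and the functions
\[
\vp'=\vp+\log v+\tfrac12\log w,\qquad\tau'=\lambda\tau_\ve,\qquad\text{where }\lambda=\zeta w^{-1/3}.
\]
Every point of $\Gamma\cap N_1$ with $\zeta\ne1$ lies in $T\cup O$, so $|h'|\ge c_1$ there. Together with \eqref{eqn:degree}, this gives (i). Condition (ii) is inherited from $M$. Condition (iii) follows from Lemma \ref{lem:SY} and $\p_\eta w=0$.

\emph{Step 5: verification of (iv).} Put $Y=\gd^\Gamma\log v$ and $W=\gd^\Gamma\log w$. By Lemma \ref{lem:SY} and $|A_\Gamma|^2\ge(f-\p_\nu\vp)^2/d$,
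\begin{equation}\label{eqn:P}
\begin{aligned}
P_\Gamma(\vp')\ge{}&P_M(\vp)+f^2+\frac{(f-\p_\nu\vp)^2}d+2\p_\nu f\\
&+\big|Y-\tfrac12W\big|^2+\tfrac12|W|^2-\frac{\lp_\Gamma w}w-\langle W,\gd\vp\rangle .
\end{aligned}
\end{equation}
If we add $n(n-1)$ to the first line of the right side and multiply by $\tau_\ve^2$, we get the square bracket in $B$.

Let $X$ be tangent to $M'$ with $|X|^2\le(n-1)^2\tau'^2+|h'|^2$. Since $\tau'\le\tau_\ve$, Step 3 applies to $X$. The inequality $|\xi_1|^2+\frac{|\xi_2|^2}{d-1}\ge\frac{|\xi_2-\xi_1|^2}d$ eliminates $Y$:
\begin{align*}
\tau'^2\big|Y-\tfrac12W\big|^2+\frac{|\tau'\gd^\Gamma\vp'-X|^2}{d-1}&\ge\frac{|\tau'\gd^\Gamma\vp-X+\tau'W|^2}d\\
&\ge\frac{|\tau'\gd^\Gamma\vp-X|^2}d-\frac2d|h'|\tau'|W|-C\tau'^2|W| .
\end{align*}
The last line is where the bound $|X|\le(n-1)\tau'+|h'|$ is used. Next,
\[
2|h'||\gd^\Gamma\tau'|\le2\lambda|h'||\gd^\Gamma\tau|+\tfrac23|h'|\tau'|W|+2|h'|\tau_\ve w^{-1/3}|\gd\zeta| .
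\]
Either $W=0$, or $d\ge7$ and hence $\frac2d+\frac23\le1$. Finally, $H_\Gamma=f-\p_\nu\vp$ is bounded, so $\lp_\Gamma w\le\tr_{T\Gamma}\gd^2w+C|\gd w|$.

Let $\cE'$ be the expression in (iv) for $M'$. Combining these estimates with \eqref{eqn:P} and Lemma \ref{lem:shield}(c), we obtain for large $L$
\begin{equation}\label{eqn:key}
\begin{aligned}
\cE'(X)\ge{}&B(\lambda)+\tau'^2\Big(\frac12|W|^2+\frac L2|W|+L(1-w^{-1})-\frac1L\Big)\\
&-|h'|\tau'|W|-2|h'|\tau_\ve w^{-1/3}|\gd\zeta| .
\end{aligned}
\end{equation}
We distinguish two cases.

Suppose first that the point lies in $T$, or that $w^{-1/3}\le\lambda_0$. In the latter situation the point lies in $O$ and $\lambda\le\lambda_0$. In both situations, \eqref{eqn:outer} and \eqref{eqn:B} give $|h'|\ge c_1$ and $B(\lambda)\ge\frac34|h'|^2$. Since $\gd\zeta_0$ vanishes outside $T$, Lemma \ref{lem:shield}(b), \eqref{eqn:eps} and \eqref{eqn:outer} give
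\[
\tau_\ve w^{-1/3}|\gd\zeta|\le\frac{|h'|}{16}+\frac CL .
\]
Also $\frac12\tau'^2|W|^2-|h'|\tau'|W|\ge-\frac12|h'|^2$. So \eqref{eqn:key} yields $\cE'(X)\ge\frac18c_1^2-C/L$.

Suppose instead that the point lies in $N_0$ and that $w^{-1/3}>\lambda_0$. If $L>1/\lambda_0$, Lemma \ref{lem:shield}(b) shows that $\zeta=1$ near the point. Hence $\tau'\ge\lambda_0\ve$ and $1-\lambda\le1-w^{-1}$. By \eqref{eqn:B} and \eqref{eqn:key},
\[
\cE'(X)\ge\delta-\frac CL+(L\lambda_0^2\ve^2-C_0)(1-w^{-1})+\Big(\frac{L\lambda_0\ve}2-|h'|\Big)\tau'|W| .
\]

In both cases $\cE'(X)>0$ once $L$ is large enough. Thus $M'$ is a $(k-1)$-configuration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:systolic}]
By Lemma \ref{lem:start}, a counterexample gives an $n$-configuration. Applying Proposition \ref{prop:descent} repeatedly, we reach a $2$-configuration. This contradicts Proposition \ref{prop:surface}.
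\end{proof}

\appendix
\section{Gluing, Regularity, and Parallel Curves}

\begin{lemma}[\cite{BMN}; see {\cite[Lemma A.2]{Wang}}]\label{lem:gluing}
Let $\Sigma$ be a closed manifold, and let $g_-$ and $g_+$ be metrics on $\Sigma\times(-1,0]$ and $\Sigma\times[0,1)$ with scalar curvature at least $\kappa$. Suppose that they induce the same metric on $\Sigma\times\{0\}$, and that $H_{g_+}<H_{g_-}$ there for the normals in the positive direction. Then for each $\ve>0$ there is a smooth metric on the union that has scalar curvature at least $\kappa-\ve$ and agrees with $g_\pm$ outside a small neighborhood of $\Sigma\times\{0\}$.
\end{lemma}

\begin{lemma}[cf.\ \cite{Gruter}, \cite{Simmons}]\label{lem:regularity}
Let $E$ minimize \eqref{eqn:bubble} in a $k$-manifold $M$, with $f$ and $\vp$ smooth, and define $\Gamma$ as in Step 1 above. Outside a relatively closed singular set, $\Gamma$ is a smooth hypersurface $\Greg$ that bounds $E$ and meets $\p M$ orthogonally along its boundary. The singular set is empty if $k\le7$, and has Hausdorff dimension at most $k-8$ otherwise.
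\end{lemma}

\begin{proof}
We use \cite[Theorem 1.1]{Simmons}. It concerns almost-minimizers of $\int_{\p^*E}\langle\mathbf A(x)\nu,\nu\rangle^{1/2}$ in an open subset of $\bR^k$, where $\mathbf A$ is uniformly elliptic and H\"older continuous. It states that their boundaries are $C^{1,\alpha}$ hypersurfaces outside a closed singular set of the stated size. The volume term in \eqref{eqn:bubble} is $O(\rho^k)$ on balls of radius $\rho$, so this applies in interior charts.

At $\p M$, reflect $E$, $g$, $\vp$ and $f$ in Fermi coordinates. The reflected coefficients are Lipschitz. The doubled set minimizes the doubled functional, because each half of a competitor is a competitor for $E$. So the same theorem applies. By symmetry, the outer normal at a regular point on $\p M$ is tangent to $\p M$. Near such a point, $\Gamma$ is a $C^{1,\alpha}$ graph that solves the prescribed mean curvature equation with a Neumann condition. Elliptic regularity gives smoothness in the interior and up to the boundary.
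\end{proof}

\begin{lemma}[Fiala, Hartman; see {\cite[Chapter 4]{SST}} and {\cite[Section 2]{BH}}]\label{lem:Fiala}
Let $M$ be a compact, connected, oriented surface with connected nonempty boundary. Let $\rho$ be the distance to $\p M$, and let $l=\max\rho$. There is a function $L\ge0$ on $(0,l)$, equal almost everywhere to the length of $\{\rho=s\}$, such that $L(0+)=|\p M|$, the function $L(s)-Cs$ is nonincreasing for some constant $C$, and
\[
L'(s)\le-2\pi\chi(M)+\int_{\{\rho>s\}}K\qquad\text{for almost every }s .
\]
\end{lemma}

\begin{thebibliography}{99}
\bibitem{Bar} C.~B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.
\bibitem{Bar2} C.~B\"ar, \emph{The lower mean curvature bound in Gromov's mean-of-the-mean-curvature conjecture}, arXiv:2609.01189.
\bibitem{Bartnik} R.~Bartnik, \emph{Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. \textbf{37} (1993), 31--71.
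\bibitem{BHHSZ} Y.~Bi, T.~Hao, S.~He, Y.~Shi and J.~Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.
\bibitem{BZ} Y.~Bi and J.~Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.
\bibitem{BH} S.~Brendle and P.-K.~Hung, \emph{Systolic inequalities and the Horowitz--Myers conjecture}, arXiv:2406.04283.
\bibitem{BH2} S.~Brendle and P.-K.~Hung, \emph{The rigidity statement in the Horowitz--Myers conjecture}, arXiv:2504.16812.
\bibitem{BMN} S.~Brendle, F.~C.~Marques and A.~Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. \textbf{185} (2011), 175--197.
\bibitem{BW} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.
\bibitem{CLSZ} J.~Chen, P.~Liu, Y.~Shi and J.~Zhu, \emph{Incompressible hypersurface, positive scalar curvature and positive mass theorem}, arXiv:2112.14442.
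\bibitem{Corvino} J.~Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.
\bibitem{FHH} G.~Frenck, B.~Hanke and S.~Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.
\bibitem{Gromov} M.~Gromov, \emph{Four lectures on scalar curvature}, in: Perspectives in Scalar Curvature, Vol.~1, World Scientific, 2023.
\bibitem{Gruter} M.~Gr\"uter, \emph{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. \textbf{58} (1987), 295--343.
\bibitem{HM} G.~T.~Horowitz and R.~C.~Myers, \emph{AdS/CFT correspondence and a new positive energy conjecture for general relativity}, Phys. Rev. D \textbf{59} (1998), 026005.
\bibitem{LUY} M.~Lesourd, R.~Unger and S.-T.~Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. \textbf{128} (2024), 257--293.
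\bibitem{LX} J.~Li and C.~Xia, \emph{An integral formula and its applications on sub-static manifolds}, J. Differential Geom. \textbf{113} (2019), 493--518.
\bibitem{Lieberman} G.~M.~Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{LSZ} P.~Liu, Y.~Shi and J.~Zhu, \emph{Positive mass theorems of ALF and ALG manifolds}, arXiv:2103.11289.
\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.
\bibitem{ST} Y.~Shi and L.-F.~Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. \textbf{62} (2002), 79--125.
\bibitem{SWW} Y.~Shi, W.~Wang and G.~Wei, \emph{Total mean curvature of the boundary and nonnegative scalar curvature fill-ins}, J. Reine Angew. Math. \textbf{784} (2022), 215--250.
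\bibitem{SST} K.~Shiohama, T.~Shioya and M.~Tanaka, \emph{The Geometry of Total Curvature on Complete Open Surfaces}, Cambridge University Press, 2003.
\bibitem{Simmons} D.~Simmons, \emph{Regularity of almost-minimizers of H\"older-coefficient surface energies}, arXiv:2008.06150.
\bibitem{Wang} Y.~Wang, \emph{Fill-ins of tori with scalar curvature bounded from below}, arXiv:2411.14667.
\bibitem{ZWang} Z.~Wang, \emph{Unbounded total mean curvature with prescribed boundary metric}, arXiv:2611.04762.
\bibitem{Woolgar} E.~Woolgar, \emph{The rigid Horowitz--Myers conjecture}, J. High Energy Phys. (2017), no.~3, 104.
\end{thebibliography}

\end{document}
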